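# A polynomial removal lemma for induced four-cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex graph that is $\varepsilon$-far from being induced $C_4$-free contains $\Omega(\varepsilon^{49}n^4)$ induced four-cycles. The best previous bound was exponentially small in a power of $1/\varepsilon$. This proves a conjecture of Gishboliner and Shapira. It also settles the last open case of Alon's question about which graphs have a polynomial induced removal lemma. The proof extends, uniformly in $\ell$, to graphs with no induced cycle of length between $4$ and $\ell$.

## 1. Introduction

An $n$-vertex graph is *$\varepsilon$-far* from a property if at least $\varepsilon n^2$ edges must be added or deleted to obtain the property. The induced removal lemma [3] says that a graph $\varepsilon$-far from being induced $H$-free contains at least $\delta_H(\varepsilon)n^{|V(H)|}$ induced copies of $H$, where $\delta_H(\varepsilon)>0$. In 2001, Alon [1] asked for which $H$ one can take $\delta_H(\varepsilon)$ polynomial in $\varepsilon$.

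### Previous results

Alon and Shapira [4] answered the question for all graphs except the four-vertex path, $C_4$ and its complement $2K_2$. Alon and Fox [2] proved a polynomial bound for the path and asked about $C_4$, as did Conlon and Fox [7].

The best known bound for $C_4$ is
$$\delta_{C_4}(\varepsilon)\ge 2^{-(1/\varepsilon)^{O(1)}}.$$
It is due to Gishboliner and Shapira [11], who conjectured that a polynomial bound holds; see also [12, Section 3.2].

For the smaller class of chordal graphs, de Joannis de Verclos [14] showed that $O(\varepsilon^{-37})$ random vertices suffice for testing. Fiat and Ron [9] estimated the distance to chordality with $\mathrm{poly}(1/\varepsilon)$ queries, and the distance to induced $C_4$-freeness with $2^{\mathrm{poly}(1/\varepsilon)}$ queries.

### New results

**Theorem 1.** There is an absolute constant $c>0$ such that every $n$-vertex graph that is $\varepsilon$-far from being induced $C_4$-free contains at least $c\,\varepsilon^{49}n^4$ induced copies of $C_4$.

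Taking complements gives the same statement for $2K_2$. Together with [2, 4], this completes the classification: *a graph $H$ with at least two vertices has a polynomial induced removal lemma if and only if $H$ or its complement is $C_4$ or a path on two, three or four vertices.*

Theorem 1 follows from a more general result. A *hole* is an induced cycle of length at least four. For $4\le \ell\le\infty$, let $\mathcal P_\ell$ be the class of graphs with no hole of length at most $\ell$. Thus $\mathcal P_4$ consists of the induced $C_4$-free graphs, and $\mathcal P_\infty$ of the chordal graphs. Let $\operatorname{dist}_\ell(G)$ be the least number of edge changes that put $G$ in $\mathcal P_\ell$, divided by $|V(G)|^2$.

Choose $v_1,\dots,v_q\in V(G)$ independently and uniformly. The *sample* $G_q$ is the graph on $[q]$ in which distinct $i,j$ are adjacent when $v_i,v_j$ are equal or adjacent.

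**Theorem 2.** There is an absolute constant $C$ such that, for all $4\le\ell\le\infty$ and $0<\varepsilon\le 1/2$, there is a positive integer
$$
q\le\begin{cases}C\varepsilon^{-16}&\text{if }\ell=4,\\ C\varepsilon^{-20}&\text{if }5\le \ell<\infty,\\ C\varepsilon^{-7}\log^2(1/\varepsilon)&\text{if }\ell=\infty\end{cases}
$$
for which every graph $G$ satisfies
$$\Pr\big(|\operatorname{dist}_\ell(G_q)-\operatorname{dist}_\ell(G)|\le\varepsilon\big)\ge 0.9 .$$

In particular, each $\mathcal P_\ell$ is testable with one-sided error using samples of these orders. For chordal graphs this lowers the exponent in [14] from $37$ to $7+o(1)$. We have not optimized the exponents. Carenini and Seth [6] recently gave a general polynomial reduction from distance estimation to testing; our proof gives estimation directly.

### Method and credit

Bucić, Chudnovsky and Codsi [5] turn the local restrictions imposed by a forbidden induced $bK_a$ into a global bound on the number of independent sets. They propose using such counts to reduce the number of events in union bounds, and ask for applications. We follow that strategy in the complement of the $2K_2$-free case.

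Our union bound needs two counts. The first is Farber's bound on maximal cliques [8], the starting point of [5]. The second is new: a bound on the number of maximal independent sets in the hypergraph of short holes of a certain universal graph (Lemma 7). It rests on a local statement, Lemma 5, which is the heart of the paper.

Three further ideas come from earlier work.

- The decomposition into a few cliques and an independent set is from [11].
- Covering a property by partition templates is from [9]. The cover constructed there for $\mathcal P_4$ has doubly exponential size, while ours has singly exponential size.
- The sampling argument adapts that of Goldreich, Goldwasser and Ron [13].

We prove the versions we need. The proofs of Theorems 1 and 2 use only the following two external results.

**Bounded differences [15].** Suppose $\Phi$ is a function of at most $q$ independent variables, and changing one variable changes $\Phi$ by at most $1/q$. Then, for $t>0$, each of $\Pr(\Phi\ge \mathbb E\Phi+t)$ and $\Pr(\Phi\le \mathbb E\Phi-t)$ is at most $e^{-2t^2q}$.

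**Elimination orderings [10].** The vertices of a chordal graph can be ordered so that the later neighbours of each vertex form a clique. We use this only for $\ell=\infty$.

## 2. Notation

Cliques may be empty. Two sets are *comparable* if one contains the other. Write $u\simeq v$ if the vertices $u,v$ are equal or adjacent. In an induced $C_4$-free graph, any four vertices, distinct or not, satisfy
$$u_1\simeq u_2\simeq u_3\simeq u_4\simeq u_1\quad\Longrightarrow\quad u_1\simeq u_3\ \text{ or }\ u_2\simeq u_4. \tag{1}$$
In particular, the common neighbours of two distinct nonadjacent vertices form a clique.

The *pullback* of a graph $H$ under a map $\pi:V\to V(H)$ is the graph on $V$ in which distinct $u,v$ are adjacent when $\pi(u)\simeq\pi(v)$. For example, $G_q$ is a pullback of $G$. Two vertices with the same image have the same closed neighbourhood, so they lie on no common hole. Hence $\pi$ maps each hole bijectively onto a hole, and $\mathcal P_\ell$ is closed under pullbacks.

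Fix $\ell$ and an integer $h\ge2$, which will be about $8/\varepsilon$. Set
$$
(k,d)=\begin{cases}(h^2,\,4)&\text{if }\ell=4,\\ (h^2,\,2h^2)&\text{if }5\le\ell<\infty,\\ (h,\,0)&\text{if }\ell=\infty,\end{cases}
\qquad\qquad m=kh+dk^3+2 .
$$

## 3. Neighbourhoods in a clique

In this section $G\in\mathcal P_\ell$ and $X$ is a clique of $G$. For $v\notin X$, let $N(v)$ denote the set of neighbours of $v$ **in $X$**. The following facts hold for vertices outside $X$.

**(N1)** If $u\simeq v$, then $N(u)$ and $N(v)$ are comparable.

**(N2)** If $y\simeq w\simeq z$ and $y\not\simeq z$, then $N(y)\cap N(z)\subseteq N(w)$.

For (N1), vertices $x\in N(u)\setminus N(v)$ and $x'\in N(v)\setminus N(u)$ would make $u,v,x',x$ violate (1). For (N2), apply (1) to $y,w,z,x$, where $x\in N(y)\cap N(z)$.

A *valley of width $r\ge1$* is an induced path $y,w_1,\dots,w_r,z$ in $G-X$ such that
$$N(w_1)=\dots=N(w_r)=:S,\qquad P:=N(y)\supsetneq S,\qquad Q:=N(z)\supsetneq S .$$
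If $r=\ell-3$, we call both the valley and its set $S$ *critical*.

**Lemma 3.** Every valley has width at least $\ell-3$. In particular, there are no valleys when $\ell=\infty$. In a critical valley, $P\cap Q=S$.

*Proof.* If $P\cap Q\ne S$, a vertex of $(P\cap Q)\setminus S$ closes the path to a hole of length $r+3$. If $P\cap Q=S$, a vertex of $P\setminus S$ and a vertex of $Q\setminus S$ close it to a hole of length $r+4$. Every hole has length greater than $\ell$, and the assertions follow. ∎

Thus $P$ and $Q$ are incomparable in a critical valley. This gives a third fact.

**(N3)** For a critical valley, a set comparable with both $P$ and $Q$ either is contained in $S$ or contains $P\cup Q$.

The next lemma gives conditions under which $X$ can be replaced by another clique.

**Lemma 4 (replacement).** Let $G'$ be obtained from $G-X$ by adding a clique $X'$, and let $N'(v)$ be the neighbourhood in $X'$ of a vertex $v$ of $G-X$. Suppose that

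(a) $N(u)\subseteq N(v)$ implies $N'(u)\subseteq N'(v)$, for all vertices $u,v$ of $G-X$;

(b) $N'(y)\cap N'(z)\subseteq N'(w_1)$ for every critical valley $y,w_1,\dots,w_r,z$ of $(G,X)$.

Then $G'\in\mathcal P_\ell$.

*Proof.* Suppose $G'$ has a hole of length at most $\ell$. It must meet $X'$, in one vertex or in two consecutive vertices. The rest of the hole is an induced path $v_0,\dots,v_t$ in $G-X$, with $t\ge1$ and $t+2\le\ell$.

The neighbour of $v_0$ on the hole that lies in $X'$ is not adjacent to $v_1$. So $N'(v_0)\not\subseteq N'(v_1)$, and (a) and (N1) give $N(v_0)\supsetneq N(v_1)$. Similarly $N(v_{t-1})\subsetneq N(v_t)$.

Consecutive sets $N(v_i)$ are comparable. The first strict increase and the last strict decrease before it therefore delimit a valley, of width $r\le t-1\le \ell-3$. By Lemma 3, $\ell$ is finite and equality holds throughout. So the whole path is a critical valley, and the hole has exactly one vertex in $X'$. That vertex belongs to $(N'(v_0)\cap N'(v_t))\setminus N'(v_1)$, contrary to (b). ∎

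The key point is that there are few critical sets, however large $X$ is.

**Lemma 5 (few critical sets).** Let $Y,W,W^*,Z$ be cliques of $G-X$, not necessarily distinct.

(i) If $\ell=4$, the critical valleys $(y,w,z)\in Y\times W\times Z$ give at most four distinct critical sets.

(ii) If $5\le\ell<\infty$, the critical valleys with $(y,w_1,w_r,z)\in Y\times W\times W^*\times Z$ give at most two distinct critical sets.

*Proof.* In both cases the critical sets in question form a chain, by (N1) applied within $W$.

**(i)** Consider two such valleys $y,w,z$ and $y',w',z'$, with sets $P,S,Q$ and $P',S',Q'$. Note that $y\simeq y'$, $w\simeq w'$ and $z\simeq z'$.

*Claim. If $S\subsetneq S'$ and $S'\notin\{P,Q\}$, then $w\not\simeq y'$, $y\simeq w'$ and $P\cup Q\subseteq S'$.*

We cannot have both $w\simeq y'$ and $w\simeq z'$, since (N2) would give $S'=P'\cap Q'\subseteq S$.

Suppose exactly one of these relations holds. By symmetry, assume $w\simeq y'$ and $w\not\simeq z'$. Applying (1) to $w,z,z',w'$ gives $z\simeq w'$. Thus $Q$ and $S'$ are comparable. Both strictly contain $S$, so $Q\cap S'\not\subseteq S$, and hence $Q\cap P'\not\subseteq S$. Now (N2), applied to $z,w,y'$, forces $z\simeq y'$.

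We therefore have $y'\simeq z\simeq z'$. By (N2), $S'\subseteq Q$, and this inclusion is strict by hypothesis. By (N1), $Q$ is comparable with both $P'$ and $Q'$, so (N3) gives $P'\subseteq Q$. Then $P\cap P'\subseteq P\cap Q=S$. This is impossible, because $P$ and $P'$ are comparable and both strictly contain $S$.

Hence $w\not\simeq y'$ and $w\not\simeq z'$. By (1), $y\simeq w'$ and $z\simeq w'$. So $S'$ is comparable with both $P$ and $Q$, and (N3) gives $P\cup Q\subseteq S'$. This proves the claim.

Now suppose there are five valleys $y_i,w_i,z_i$, with sets $P_i,S_i,Q_i$ and $S_1\subsetneq\dots\subsetneq S_5$. Either $S_{i+1}\in\{P_i,Q_i\}$ or the claim applies, and in both cases $S_{i+1}$ contains $P_i$ or $Q_i$. So $S_{i+2}$ strictly contains one of these two incomparable sets, and therefore equals neither.

The claim thus applies to the pairs of valleys $(1,3)$ and $(3,5)$. It gives
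$$y_1\simeq w_3,\qquad Q_1\subseteq S_3,\qquad w_3\not\simeq y_5 .$$
Since $y_1\simeq y_5$, we can apply (N2) to $w_3,y_1,y_5$, obtaining $S_3=S_3\cap P_5\subseteq P_1$. Then $Q_1\subseteq P_1$, a contradiction.

**(ii)** We use two observations about vertices outside $X$.

(A) *If $u\simeq w\simeq v$, and both $N(u)$ and $N(v)$ strictly contain $N(w)$, then $u\simeq v$.* Otherwise $u,w,v$ is a valley of width $1<\ell-3$.

(B) *If $y,w_1,\dots,w_r,z$ is a critical valley, $u\simeq w_1$ and $N(u)\supseteq Q$, then $u\simeq z$.* Otherwise, note that $u\notin\{w_1,\dots,w_r\}$, and take a shortest $u$–$z$ path with interior in that set. A vertex of $Q\setminus S$ closes this path to a hole of length at most $r+3=\ell$.

Suppose there are three valleys with $S_1\subsetneq S_2\subsetneq S_3$. Write the $i$th as $y_i,a_i,\dots,b_i,z_i$, where $a_i\in W$ and $b_i\in W^*$.

For $i<j$, applying (A) to $y_i,a_i,a_j$ gives $y_i\simeq a_j$. Similarly $z_i\simeq b_j$. By (N1) and (N3), $S_j\supseteq P_i\cup Q_i$, so $S_j$ strictly contains each of $P_i$ and $Q_i$.

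Now (A), applied to $a_2,y_1,y_3$, gives $a_2\simeq y_3$. Next (B), applied to the second valley with $u=y_3$, gives $y_3\simeq z_2$. Finally (A), applied to $y_3,z_2,z_3$, gives $y_3\simeq z_3$. But the ends of a valley are distinct and nonadjacent, a contradiction. ∎

By Lemmas 3 and 5 and the choice of $d$, the following holds for every $\ell$.

**(∗)** If $G-X$ is partitioned into at most $k$ cliques, then for each triple $(Y,W,Z)$ of parts, the critical valleys with $(y,w_1,z)\in Y\times W\times Z$ give at most $d$ critical sets. In particular, there are at most $dk^3$ critical sets in total.

## 4. A universal graph

Let $U$ be the graph with vertex set $[k]\times[m]^k$ defined as follows. Each set $U_i=\{i\}\times[m]^k$ is a clique. For $i<j$, the vertices $(i,\mathbf a)$ and $(j,\mathbf b)$ are adjacent if and only if $a_j\ge b_i$.

**Lemma 6 (rounding).** Let $G\in\mathcal P_\ell$ have $n$ vertices, partitioned into cliques $X_1,\dots,X_k$. Then $G$ has a spanning subgraph $G'\in\mathcal P_\ell$ such that

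1. $|E(G)\setminus E(G')|\le n^2/h$;
2. every clique of $G$ becomes a clique of $G'$ after removing at most $n/h$ vertices;
3. $G'$ is a pullback of $U$.

*Proof.* We perform steps $j=1,\dots,k$, keeping the graph in $\mathcal P_\ell$ and keeping each $X_i$ a clique. At step $j$, use the notation of Section 3 for the current graph and $X=X_j$. Skip the step if $X$ is empty.

For each $i\ne j$, the sets $N(v)$ with $v\in X_i$ form a chain, by (N1). Let $\mathcal B$ consist of

- all critical sets, and
- for each of these chains and each $t\in[h]$, its smallest member of size at least $t|X|/h$, if there is one.

By (∗), $|\mathcal B|\le dk^3+kh=m-2$. For $A\subseteq X$ define
$$\varphi(A)=\bigcup\{B\in\mathcal B:B\subseteq A\}.$$
For every $v\notin X$, replace its neighbourhood $N(v)$ in $X$ by $\varphi(N(v))$.

The map $\varphi$ preserves inclusions, so condition (a) of Lemma 4 holds. For a critical valley,
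$$\varphi(P)\cap\varphi(Q)\subseteq P\cap Q=S=\varphi(S),$$
so (b) holds too. The new graph is therefore in $\mathcal P_\ell$.

For $v\notin X$, put $t=\lfloor h|N(v)|/|X|\rfloor$. If $t\ge 1$, then $N(v)$ contains a member of $\mathcal B$ of size at least $t|X|/h$. So in all cases
$$|N(v)\setminus\varphi(N(v))|\le |X|/h. \tag{2}$$
Summing (2) over all vertices and all steps proves assertion 1.

Let $K\not\subseteq X$ be a clique before step $j$. The sets $N(v)$ with $v\in K\setminus X$ form a chain. Its smallest member $A$ contains $K\cap X$. After the step, each vertex of $K\setminus X$ is still adjacent to all of $\varphi(A)$. Removing $A\setminus\varphi(A)$ from $K$ thus leaves a clique, and by (2) this removes at most $|X_j|/h$ vertices. Cliques inside $X$ are unaffected. Summing over $j$ proves assertion 2.

For $i<j$, the edges between $X_i$ and $X_j$ do not change after step $j$. Along a chain of sets $A$, the family $\{B\in\mathcal B:B\subseteq A\}$ only grows, so $\varphi$ takes at most $|\mathcal B|+1\le m-1$ values on the chain. List the final neighbourhoods in $X_j$ of the vertices of $X_i$ as $A_1\subsetneq\dots\subsetneq A_p$, where $p\le m-1$.

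For $u\in X_i$, let $a_j(u)$ be the index of its neighbourhood in this list. For $v\in X_j$, let $a_i(v)$ be the least index of a listed set containing $v$, or $m$ if there is none. Then $u$ and $v$ are adjacent exactly when $a_j(u)\ge a_i(v)$.

Do this for all $i<j$, and set $a_i(u)=1$ for $u\in X_i$. The map sending $u\in X_i$ to $(i,(a_1(u),\dots,a_k(u)))$ proves assertion 3. ∎

Let $\mathcal M$ be the family of inclusion-maximal sets $M\subseteq V(U)$ with $U[M]\in\mathcal P_\ell$. The trivial bound $|\mathcal M|\le2^{km^k}$ is doubly exponential in $k$. The next lemma removes one exponential.

**Lemma 7 (counting).** $|\mathcal M|\le 8^{\,mk^3(1+dk)}$.

*Proof.* Fix $i\in[k]$. We bound the number of possible sets $X=M\cap U_i$ with $M\in\mathcal M$.

For $j\ne i$, the neighbourhoods in $U_i$ of the vertices of $U_j$ form a chain $\mathcal D_j$ of at most $m$ sets. This chain does not depend on $M$. Use the notation of Section 3 for the graph $U[M]$ and its clique $X$, and record the following data.

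1. For all $j,j'\ne i$, record the set of pairs $(A,B)\in\mathcal D_j\times\mathcal D_{j'}$ with $A\cap X\subseteq B$.
2. For all $j,j',j''\ne i$, consider each critical set $S$ arising from a critical valley with $(y,w_1,z)\in U_j\times U_{j'}\times U_{j''}$. Record the smallest $D\in\mathcal D_{j'}$ with $D\cap X=S$. Record also the set of pairs $(A,B)\in\mathcal D_j\times\mathcal D_{j''}$ with $A\cap B\cap X\subseteq D$.

We show that the record determines $X$. Let $X'$ consist of all $x\in U_i$ that satisfy every recorded implication. These are $x\in A\Rightarrow x\in B$ for item 1, and $x\in A\cap B\Rightarrow x\in D$ for item 2. Then $X'$ is determined by the record, and $X\subseteq X'$.

We apply Lemma 4 to $U[M\cup X']$. Item 1 gives condition (a). For (b), take a critical valley with set $S$, and let $A,D',B$ be the neighbourhoods in $U_i$ of its vertices $y,w_1,z$. The set $D$ recorded for $S$ satisfies $D\subseteq D'$ by minimality. Also $A\cap B\cap X=S\subseteq D$ by Lemma 3. Hence $A\cap B\cap X'\subseteq D\subseteq D'$, which is (b). So $U[M\cup X']\in\mathcal P_\ell$, and the maximality of $M$ gives $X'=X$.

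It remains to count records. Each recorded set of pairs is monotone in each coordinate. It is therefore cut out by a monotone lattice path in a grid of size at most $m\times m$, and has at most $\binom{2m}{m}\le4^m$ possible values. By (∗), item 2 has at most $d$ entries for each triple of indices. The number of records is thus at most
$$4^{mk^2}(1+m4^m)^{dk^3}\le 8^{\,mk^2(1+dk)} .$$
Multiplying over $i\in[k]$ proves the lemma. ∎

## 5. Templates

We now extend the description to all graphs in $\mathcal P_\ell$.

**Lemma 8.** Every $n$-vertex graph $G\in\mathcal P_\ell$ has a vertex partition into cliques $X_1,\dots,X_k$ and a set $R$ with the following property. By deleting at most $3n^2/h$ edges, each meeting $R$, one can make $R$ independent and make the neighbourhood of each vertex of $R$ a clique.

*Proof.* Successively let $X_i$ be a largest clique among the vertices not yet used, and let $R$ be what remains after $k$ steps. Every clique in $R$ has at most $|X_k|\le n/k$ vertices.

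Suppose $\ell=\infty$, so that $k=h$. Take an elimination ordering and delete every edge whose later end lies in $R$. Each vertex has at most $n/k$ later neighbours in $R$, so at most $n^2/h$ edges are deleted. A vertex of $R$ keeps only its later neighbours outside $R$, and these form a clique.

Suppose $\ell<\infty$, so that $k=h^2$. For each $y\in R$, choose a maximal collection of disjoint nonadjacent pairs among the neighbours of $y$. Let $\nu(y)$ be the number of pairs chosen. Between any two chosen pairs there is a further nonadjacent pair, since $G$ has no induced $C_4$. The neighbourhood of $y$ therefore contains at least $\nu(y)+\binom{\nu(y)}2\ge\nu(y)^2/2$ nonadjacent pairs.

The common neighbours of a nonadjacent pair form a clique, so at most $n/k$ of them lie in $R$. Double counting and the Cauchy–Schwarz inequality give
$$\sum_{y\in R}\nu(y)^2\le \frac{n^3}{k},\qquad \sum_{y\in R}\nu(y)\le\frac{n^2}{h}.$$

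For each $y\in R$, delete the $2\nu(y)$ edges from $y$ to its chosen pairs. By maximality, the remaining neighbours of $y$ form a clique of $G$, so at most $n/k$ of them lie in $R$. Now delete all remaining edges inside $R$. In total at most $2n^2/h+n^2/k\le3n^2/h$ edges are deleted, and no edge of $G-R$ is touched. ∎

The next lemma is due to Farber [8]. Its proof is the induction described in the concluding remarks of [5].

**Lemma 9.** An induced $C_4$-free graph $G$ on $n\ge1$ vertices has at most $n^2$ maximal cliques.

*Proof.* The case $n=1$ is clear. For $n\ge2$, fix a vertex $v$. The map $K\mapsto K\setminus\{v\}$ is injective on maximal cliques. By induction, at most $(n-1)^2$ of them have an image that is maximal in $G-v$.

For any other maximal clique $K$, some vertex $u\notin K\cup\{v\}$ is adjacent to all of $K\setminus\{v\}$. Maximality of $K$ forces $v\in K$ and $u\not\simeq v$. The common neighbours of $u$ and $v$ form a clique containing $K\setminus\{v\}$, so $K$ consists of $v$ and all these common neighbours. Thus $u$ determines $K$, and there are at most $n-1$ such cliques. ∎

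A *template* $T$ consists of a finite set $\Sigma$ of labels and a symmetric rule $\rho:\Sigma^2\to\{0,1,*\}$. For vertices $u,v$ of a graph $G$ and labels $a,b$, put
$$
\lambda(u,a;v,b)=\begin{cases}1&\text{if }\rho(a,b)=1\text{ and }u\not\simeq v,\\ 1&\text{if }\rho(a,b)=0\text{ and }u\simeq v,\\ 0&\text{otherwise.}\end{cases}
$$
For an $n$-vertex graph $G$, define
$$\operatorname{cost}_T(G)=\frac1{n^2}\min_{\sigma:V(G)\to\Sigma}\ \sum_{\{u,v\}\in\binom{V(G)}2}\lambda(u,\sigma(u);v,\sigma(v)).$$

**Proposition 10.** There is a family $\mathcal T$ of at most $8^{mk^3(1+dk)}$ templates, each with at most $s:=2k^2m^{2k}$ labels, such that every graph $G$ satisfies
$$\operatorname{dist}_\ell(G)\le\min_{T\in\mathcal T}\operatorname{cost}_T(G)\le\operatorname{dist}_\ell(G)+\frac4h .$$

*Proof.* Define one template for each $M\in\mathcal M$. Its labels are the vertices of $M$ and the maximal cliques of $U[M]$. The rule is as follows.

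- For vertices $a,b\in M$, set $\rho(a,b)=1$ if $a\simeq b$, and $\rho(a,b)=0$ otherwise.
- For a vertex $a$ and a maximal clique $K$, set $\rho(a,K)=*$ if $a\in K$, and $\rho(a,K)=0$ otherwise.
- For maximal cliques $K,K'$, possibly equal, set $\rho(K,K')=0$.

Lemmas 7 and 9 give the size bounds, since $|M|\le km^k$.

Consider a graph with a labelling of cost zero. The vertices with labels in $M$ induce a pullback of $U[M]$, which is in $\mathcal P_\ell$. Every other vertex has a clique as its neighbourhood, so lies on no hole. The graph is therefore in $\mathcal P_\ell$. Any labelled graph can be brought to cost zero by changing the pairs that violate the rule. This proves the first inequality.

For the second inequality, it suffices to show that each $n$-vertex $G\in\mathcal P_\ell$ can be brought to cost zero, for some template, by at most $4n^2/h$ edge changes.

First make the deletions of Lemma 8. Next apply Lemma 6 to $G-R$, which has $n'=n-|R|$ vertices. By assertion 2 of that lemma, deleting at most $n'/h$ further edges at each $y\in R$ makes its neighbourhood a clique again. The total number of deletions is at most
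$$\frac{3n^2}h+\frac{(n')^2}h+\frac{|R|\,n'}h\le\frac{4n^2}h .$$

The resulting graph on $V(G)\setminus R$ is in $\mathcal P_\ell$ and is the pullback of $U$ under a map $\pi$. Choosing one preimage of each point shows that the image of $\pi$ induces a graph in $\mathcal P_\ell$. So the image lies in some $M\in\mathcal M$. Label each $v\notin R$ by $\pi(v)$. Label each $y\in R$ by a maximal clique of $U[M]$ containing the image of its neighbourhood. This labelling has cost zero. ∎

## 6. Sampling

The templates have exponentially many labels. We therefore need a sampling bound that is polylogarithmic in both the number of labels and the number of templates.

**Lemma 11.** Let $\mathcal T$ be a finite nonempty family of templates, each with at most $s$ labels. Let $q$ be a positive multiple of $h$, put $p=\lceil h^2\ln(2qs)\rceil$, and suppose that
$$q\ge 2h^2\big(\ln(20|\mathcal T|)+hp\ln(qs)\big). \tag{3}$$
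Then for every graph $G$, with probability at least $0.95$,
$$\operatorname{cost}_T(G)\le\operatorname{cost}_T(G_q)+\frac4h\qquad\text{for all }T\in\mathcal T .$$

*Proof.* Split $[q]$ into fixed blocks $I_1,\dots,I_h$ of equal size, and let $\tau(i)$ be the index of the block containing $i$. Fix an order on the labels of each template.

A *fingerprint* for $T$ consists of $h$ lists, each of $p$ pairs $(j,b)\in[q]\times\Sigma$. There are at most $(qs)^{hp}$ fingerprints for $T$. Given the sample, a fingerprint defines maps $f_1,\dots,f_h:V(G)\to\Sigma$: let $f_t(v)$ be the first label $a$ minimizing
$$\frac1p\sum_{(j,b)\text{ in list }t}\lambda(v,a;v_j,b). \tag{4}$$
These maps depend on the sample only through the vertices $v_j$ whose indices occur in the fingerprint.

*Step 1: some fingerprint labels the sample almost optimally.* Fix the sample and $T$. For a labelling $\sigma$ of $[q]$, let
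$$L(\sigma)=\frac1{q^2}\sum_{\{i,j\}:\ \tau(i)\ne\tau(j)}\lambda(v_i,\sigma(i);v_j,\sigma(j)).$$
Start with an optimal labelling of $G_q$, so that $L(\sigma)\le\operatorname{cost}_T(G_q)$. We relabel the blocks in turn.

At stage $t$, choose $p$ indices $j\notin I_t$ independently and uniformly. Form list $t$ from these indices and their current labels $\sigma(j)$. For fixed $i\in I_t$ and $a\in\Sigma$, the average (4) at $v=v_i$ has expectation
$$g_i(a)=\frac1{q-q/h}\sum_{j\notin I_t}\lambda(v_i,a;v_j,\sigma(j)).$$
It differs from $g_i(a)$ by more than $1/h$ with probability at most $2e^{-2p/h^2}<1/(qs)$. We may therefore fix a list for which the difference is at most $1/h$ for all $i\in I_t$ and all $a\in\Sigma$.

Now replace $\sigma(i)$ by $f_t(v_i)$ for every $i\in I_t$. Each $g_i(\sigma(i))$ increases by at most $2/h$. Pairs inside $I_t$ do not contribute to $L$, so $L$ increases by at most
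$$\frac1{q^2}\cdot\frac qh\cdot q\cdot\frac2h=\frac2{h^2}.$$
After $h$ stages we have a fingerprint whose labelling $\sigma(i)=f_{\tau(i)}(v_i)$ satisfies
$$L(\sigma)\le\operatorname{cost}_T(G_q)+\frac2h. \tag{5}$$

*Step 2: no fingerprint does much better on the sample than is possible on $G$.* Fix $T$ and a fingerprint $F$ before drawing the sample. Let $J$ be the set of indices occurring in $F$. Then $|J|\le hp\le q/h$, by (3). Condition on $(v_j)_{j\in J}$, which fixes $f_1,\dots,f_h$.

Let $\mu$ be the mean of $\lambda(u,f_t(u);v,f_{t'}(v))$ over independent uniform $u,v\in V(G)$ and $t,t'\in[h]$. Label each vertex $u$ of $G$ by $f_{t(u)}(u)$, where the $t(u)\in[h]$ are independent and uniform. The expected number of violating pairs is at most $\mu|V(G)|^2/2$. Hence $\operatorname{cost}_T(G)\le\mu/2$.

Define
$$\Phi_{T,F}=\frac1{q^2}\sum_{\substack{\{i,j\}\subseteq[q]\setminus J\\ \tau(i)\ne\tau(j)}}\lambda\big(v_i,f_{\tau(i)}(v_i);v_j,f_{\tau(j)}(v_j)\big).$$
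Of the $q^2$ ordered pairs of indices, a fraction $1/h$ lie within a block, and a fraction at most $2/h$ meet $J$. So, conditionally,
$$\mathbb E\,\Phi_{T,F}\ge\frac12\Big(\mu-\frac3h\Big)\ge\operatorname{cost}_T(G)-\frac3{2h}.$$
Changing one $v_i$ with $i\notin J$ changes $\Phi_{T,F}$ by at most $1/q$. By bounded differences, the inequality
$$\Phi_{T,F}\ge\operatorname{cost}_T(G)-\frac2h \tag{6}$$
fails with probability at most $e^{-q/(2h^2)}$. This bound holds for every value of $(v_j)_{j\in J}$, and hence unconditionally.

By (3) and the union bound, with probability at least $0.95$, inequality (6) holds for all $T$ and $F$ simultaneously. The fingerprint $F$ and labelling $\sigma$ from Step 1 satisfy $\Phi_{T,F}\le L(\sigma)$. Combining (5) and (6) finishes the proof. ∎

## 7. Proofs of the theorems

**Proof of Theorem 2.** Put $h=\lceil8/\varepsilon\rceil$, and take $\mathcal T$ and $s$ from Proposition 10. The right side of (3) is
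$$O\big(h^2\ln|\mathcal T|+h^5\ln^2(qs)\big).$$
Hence (3) holds for a multiple $q$ of $h$ of the size shown below. All implied constants are absolute.

| | $m$ | $\ln\lvert\mathcal T\rvert$ | $\ln s$ | $q$ |
|---|---|---|---|---|
| $\ell=4$ | $O(h^6)$ | $O(h^{14})$ | $O(h^2\log h)$ | $O(h^{16})$ |
| $5\le\ell<\infty$ | $O(h^8)$ | $O(h^{18})$ | $O(h^2\log h)$ | $O(h^{20})$ |
| $\ell=\infty$ | $O(h^2)$ | $O(h^{5})$ | $O(h\log h)$ | $O(h^7\log^2h)$ |

By Proposition 10 and Lemma 11, with probability at least $0.95$,
$$\operatorname{dist}_\ell(G)\le\min_T\operatorname{cost}_T(G)\le\min_T\operatorname{cost}_T(G_q)+\frac4h\le\operatorname{dist}_\ell(G_q)+\frac8h .$$

For the other direction, let $G'\in\mathcal P_\ell$ be a closest graph to $G$, and form $G'_q$ from the same sampled vertices. It is a pullback of $G'$, so it lies in $\mathcal P_\ell$. Therefore
$$\operatorname{dist}_\ell(G_q)\le\Psi:=\frac{|E(G_q)\,\triangle\, E(G'_q)|}{q^2}.$$
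We have $\mathbb E\Psi\le\operatorname{dist}_\ell(G)$, and changing one sampled vertex changes $\Psi$ by at most $1/q$. Thus $\Psi\le\operatorname{dist}_\ell(G)+1/h$ with probability at least $1-e^{-2q/h^2}\ge0.95$. Since $8/h\le\varepsilon$, the theorem follows. ∎

**Proof of Theorem 1.** Let $G$ have $n$ vertices and $N_4$ induced four-cycles, and suppose $\operatorname{dist}_4(G)\ge\varepsilon$. Apply Theorem 2 with $\ell=4$ and error $\varepsilon/2$. It gives $q=O(\varepsilon^{-16})$ such that $\operatorname{dist}_4(G_q)\ge\varepsilon/2$ with probability at least $0.9$.

Suppose $G_q$ has $t$ induced four-cycles. Isolating one vertex of each makes it induced $C_4$-free and deletes at most $tq$ edges. So $t\ge q\operatorname{dist}_4(G_q)$, and hence $\mathbb E\,t\ge0.45\,\varepsilon q$.

Four indices induce a four-cycle in $G_q$ exactly when their sampled vertices are distinct and induce a four-cycle in $G$. Consequently
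$$\mathbb E\,t=\binom q4\frac{24N_4}{n^4}\le \frac{q^4N_4}{n^4}.$$
It follows that $N_4\ge0.45\,\varepsilon q^{-3}n^4=\Omega(\varepsilon^{49}n^4)$. ∎

## References

1. N. Alon, Testing subgraphs in large graphs, *Random Structures & Algorithms* 21 (2002). Preliminary version in FOCS 2001.
2. N. Alon and J. Fox, Easily testable graph properties, *Combin. Probab. Comput.* 24 (2015).
3. N. Alon, E. Fischer, M. Krivelevich and M. Szegedy, Efficient testing of large graphs, *Combinatorica* 20 (2000).
4. N. Alon and A. Shapira, A characterization of easily testable induced subgraphs, *Combin. Probab. Comput.* 15 (2006).
5. M. Bucić, M. Chudnovsky and J. Codsi, Counting independent sets in structured graphs, arXiv preprint, June 2024.
6. G. Carenini and C. Seth, Testing implies distance estimation with polynomial loss, arXiv:2611.04276.
7. D. Conlon and J. Fox, Graph removal lemmas, *Surveys in Combinatorics 2013*; arXiv:1211.3487.
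8. M. Farber, On diameters and radii of bridged graphs, *Discrete Math.* 73 (1989).
9. N. Fiat and D. Ron, On efficient distance approximation for graph properties, SODA 2021; arXiv:2001.01452.
10. D. R. Fulkerson and O. A. Gross, Incidence matrices and interval graphs, *Pacific J. Math.* 15 (1965).
11. L. Gishboliner and A. Shapira, Efficient removal without efficient regularity, *Combinatorica* 39 (2019); arXiv:1709.08159.
12. L. Gishboliner and A. Shapira, Polynomial property testing, *Computer Science Review* 58 (2025), 100806; arXiv:2508.16878.
13. O. Goldreich, S. Goldwasser and D. Ron, Property testing and its connection to learning and approximation, *J. ACM* 45 (1998).
14. R. de Joannis de Verclos, Chordal graphs are easily testable, arXiv:1902.06135.
15. C. McDiarmid, On the method of bounded differences, *Surveys in Combinatorics 1989*.
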